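\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Irredundant covers]{An exponential bound for the index of an irredundant cover of a group by subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, if a group is the union of $k$ subgroups none of which can be omitted, then their intersection has index at most $2^{21(k-1)}$. Thus B.~H.~Neumann's covering function grows exponentially, rather than factorially. For covers by cosets, where the index can be as large as $k!$, we obtain an exponential bound for all finite groups whose alternating sections have bounded degree.
\end{abstract}
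\maketitle

\section{Introduction}

A cover of a group $G$ by cosets $x_1H_1,\ldots,x_kH_k$ is \emph{irredundant} if no member can be omitted, and its \emph{index} is $|G:H_1\cap\cdots\cap H_k|$. In 1954, B.~H.~Neumann~\cite{Neumann} proved that the index of an irredundant cover is finite and bounded in terms of $k$. Tomkinson~\cite{Tomkinson} showed that the optimal bound is $k!$. It is attained in $\Sym(k)$ by the cosets $\{g\mid g(i)=1\}$, for $1\le i\le k$.

Covers by subgroups are less well understood. Let $f(k)$ be the largest index of an irredundant cover of a group by $k\ge3$ subgroups. Tomkinson proved that $f(k)\le (k-2)^3(k-3)!$ for $k\ge5$, whereas the known lower bounds are exponential. This gap leads to the following long-standing problem, see~\cite{NPT1}.

\begin{question}\label{q}
Is there a constant $c$ such that $f(k)\le c^k$ for every $k$?
\end{question}

Pyber~\cite{Pyber} singled out the case of abelian groups, and Szegedy~\cite{Szegedy} conjectured an exponential bound for coset covers of abelian groups. For these covers Nagy, Pach and Tomon proved the bound $e^{O(k\log\log k)}$ in~\cite{NPT1}, and they announced the bound $2^{O(k)}$ in the preprint~\cite{NPT2}. For arbitrary groups, we know of no earlier upper bound of the form $e^{o(k\log k)}$.

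We answer Question~\ref{q} affirmatively.

\begin{thm}\label{main}
If a group $G$ is irredundantly covered by the subgroups $H_1,\ldots,H_k$, then
$$|G:H_1\cap\cdots\cap H_k|\le 2^{21(k-1)}.$$
\end{thm}

Only the constant $21$ can be improved. Indeed, let $\langle r,s\rangle$ be dihedral, with $r$ a rotation of order $2^{k-2}$. The subgroups $\langle r\rangle$, $\langle s\rangle$ and $\langle r^{2^i},r^{2^{i-1}}s\rangle$, for $1\le i\le k-2$, form an irredundant cover with trivial intersection. Hence $f(k)\ge2^{k-1}$.

Our second result shows that the factorial behaviour of coset covers requires large alternating sections. Tomkinson's example shows that the base of the exponential below must grow at least linearly with $m$.

\begin{thm}\label{cosets}
Let $m\ge4$ and let $G$ be a finite group having no section $\Alt(n)$ with $n>m$. Then every irredundant cover of $G$ by $k$ cosets has index at most $(2m^4)^{k-1}$. In particular, if $G$ is soluble, the index is at most $2^{9(k-1)}$.
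\end{thm}

We reduce both theorems to statements about maximal subgroups. We then use the method by which Lucchini, Moscatiello and Spiga~\cite{LMS} bounded the number of maximal systems of imprimitivity of a transitive group: the maximal subgroups are split according to a crown, and the problem moves to a single crown-based power. There a maximal subgroup supplementing the socle either meets it in a maximal submodule, or contains all but at most two of its non-abelian minimal normal subgroups. The classification of the finite simple groups is not needed.

\section{Preliminaries}

By Neumann's theorem, in Theorem~\ref{main} we may factor out the core of $H_1\cap\cdots\cap H_k$ and assume that $G$ is finite. So all groups are finite from now on. Cosets are left cosets and logarithms are to the base $2$. We write $[k]:=\{1,\ldots,k\}$ and $H_J:=\bigcap_{j\in J}H_j$, with $H_\emptyset:=G$.

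Sets $C_1,\ldots,C_k$ cover a set $X$ \emph{irredundantly} if their union contains $X$ and each $C_i$ has a \emph{private point}, that is, a point of $X\cap C_i$ lying in no other $C_j$. Every finite cover has an irredundant subcover. We often use the following remark: if $C$ is a coset of $H$, $x\notin C$ and $K\le H$, then $xK\cap C=\emptyset$.

\subsection{Crown-based powers and crowns}

A group $L$ is \emph{monolithic primitive} if it has a core-free maximal subgroup and a unique minimal normal subgroup $N$. Its \emph{crown-based power} $L_d$ consists of the elements of $L^d$ whose coordinates are all congruent modulo $N$. The socle of $L_d$ is $N^d$. The next lemma combines \cite[Lemma~1.3.6]{BE} and \cite[Proposition~11]{DL}, as in~\cite[Section~2.3]{LMS}.

\begin{lemma}\label{crown}
Let $G\ne1$ have trivial Frattini subgroup. There exist normal subgroups $R$ and $W\neq1$ of $G$, a monolithic primitive group $L$ with socle $N$, and $d\ge1$, such that $R\cap W=1$, $G/R\cong L_d$, and $WR/R$ is the socle of $G/R$. Moreover, every maximal subgroup of $G$ contains $W$ or $R$.
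\end{lemma}

For non-abelian crowns we need the following estimate. Its second part is where subgroups behave better than cosets.

\begin{lemma}\label{local}
Let $N$ be a non-abelian minimal normal subgroup of $G$ and let $L:=G/C_G(N)$. Suppose that $zN$ is covered by cosets $C_1,\ldots,C_s$ of maximal subgroups $M_1,\ldots,M_s$, none of which contains $N$.
\begin{enumerate}
\item Either $|L|\le4^s$, or $N\cong\Alt(n)$ and $|L|\le n!$ for some $n$ with $9\le n\le s$.
\item If $C_i=M_i$ for every $i$, then $\log|L|\le3s$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $G=M_iN$, the coset $C_i$ contains a proportion $1/|G:M_i|$ of $zN$. So we may assume that $n:=|G:M_1|\le s$. The core of $M_1$ centralizes $N$, and hence $L$ is a quotient of the primitive group $P$ induced by $G$ on the $n$ cosets of $M_1$. If $|P|\le4^n$, both parts follow. By Praeger and Saxl~\cite{PS}, a primitive group of degree $n$ not containing $\Alt(n)$ has order less than $4^n$. Since $n!\le4^n$ for $n\le8$, in the remaining case $n\ge9$ and $N$ acts on the $n$ points as $\Alt(n)$, faithfully. This proves (1).

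For (2), recall that the numbers of even and odd derangements of $n$ points differ by $n-1$. Thus at least a third of the elements of $zN$ act as derangements. For $n\ge9$, the only proper subgroups of $\Alt(n)$ of index less than $\binom n2$ are the point stabilizers~\cite[Theorem~5.2A]{DM}. So, if $|G:M_i|<\binom n2$, then $M_i\cap N$ has a unique fixed point, and $M_i$ fixes it too. The derangements are therefore covered by subgroups of index at least $\binom n2$. Hence $3s\ge\binom n2\ge\log n!\ge\log|L|$.
\end{proof}

\subsection{Basic facts on subnormal subgroups}

Let $\mathcal T(G)$ be the set of non-identity perfect subnormal subgroups $T$ of $G$ having a unique maximal normal subgroup $T^*$. Set
$$w(T):=\log|T:T^*|\qquad\text{and}\qquad \nu(G):=\sum_{T\in\mathcal T(G)}w(T).$$
These subgroups, and the next lemma, go back to Wielandt~\cite{Wielandt}.

\begin{lemma}\label{heads}
Let $N\unlhd G$. Then $T\mapsto TN/N$ is a bijection from $\{T\in\mathcal T(G)\mid T\nleq N\}$ to $\mathcal T(G/N)$ which preserves $w$. Consequently $\nu(G)=\nu(N)+\nu(G/N)$, and $2^{\nu(G)}$ is the product of the orders of the non-abelian composition factors of $G$.
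\end{lemma}

\begin{proof}
First we show, by induction on $|G|$, that if $T\in\mathcal T(G)$ and $T\le AB$ with $A,B\unlhd G$, then $T\le A$ or $T\le B$. If $T=G$, this holds because $A$ and $B$ cannot both lie in $T^*$. Otherwise $T$ lies in a proper normal subgroup $K$. Then $T=[T,T]\le[K,AB]\le(K\cap A)(K\cap B)$, and induction applies to $K$.

Clearly, the map in the statement is well defined and preserves $w$. Suppose $TN=SN$, with $T$ and $S$ in its domain, and take a series $S=S_r\unlhd\cdots\unlhd S_0=G$. If $T\le S_i$ with $i<r$, then $T\le S(N\cap S_i)\le S_{i+1}(N\cap S_i)$, and so $T\le S_{i+1}$ by the first paragraph. Thus $T\le S$, and $T=S$ by symmetry.

Given $\bar T\in\mathcal T(G/N)$, choose a subnormal subgroup $T$ of $G$ minimal subject to $TN/N=\bar T$. Then $T$ is perfect, and each of its proper normal subgroups maps into $\bar T^*$. Hence $T\in\mathcal T(G)$, and the map is surjective. The last sentence of the lemma follows.
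\end{proof}

\begin{lemma}\label{closure}
Let $\mathcal S\subseteq\mathcal T(G)$ and, for $g\in G$, let $Y(g):=\langle T^{g^i}\mid T\in\mathcal S,\ i\in\mathbb Z\rangle$. If $y\in Y(z)$, then $Y(zy)=Y(z)$.
\end{lemma}

\begin{proof}
We have $Y(zy)\le Y(z)$, and $Y(zy)$ is subnormal because it is a join of subnormal subgroups~\cite{Wielandt}. Its normal closure in $Y(z)$ is normalized by $zy$ and by $y$, hence by $z$. So this normal closure is $Y(z)$. A proper subnormal subgroup has proper normal closure, and the result follows.
\end{proof}

\subsection{Covers by hyperplanes}

Up to the constant, the next lemma is a case of the result announced in~\cite{NPT2}, and we do not claim the statement as new. We give a full proof. The vanishing product and the rescaling of the linear forms come from the work of Nagy, Pach and Tomon~\cite{NPT1,NPT2}. Recording a bipartite forest by its degrees is a device from the theory of root polytopes~\cite[Section~12]{Postnikov}.

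\begin{lemma}\label{hyper}
Let $p$ be a prime. An irredundant cover of an elementary abelian $p$-group by $k$ cosets of maximal subgroups has index at most $2^{7(k-1)}$.
\end{lemma}

\begin{proof}
Factor out the intersection of the subgroups. We obtain an irredundant cover of $V=\mathbb F_p^n$ by hyperplanes $\{x\mid \ell_j(x)=t_j\}$, where $\ell_1,\ldots,\ell_k$ span the dual space $V^*$. The index is $p^n$, and $k\ge2$. Fix $a=(a_1,\ldots,a_k)\in(\mathbb F_p\setminus\{0\})^k$.

We claim that, for each proper subspace $F$ of $V^*$, there is a non-empty set $J\subseteq\{j\mid\ell_j\notin F\}$ with $\sum_{j\in J}a_j\ell_j\in F$. Take a private point $x$ of some hyperplane with $\ell_i\notin F$. Then $x+F^\perp$ misses all the hyperplanes with $\ell_j\in F$. Hence, with $\zeta$ a primitive complex $p$th root of unity,
$$\prod_{j\,:\,\ell_j\notin F}\left(1-\zeta^{a_j(\ell_j(x+y)-t_j)}\right)=0\qquad\text{for every }y\in F^\perp.$$
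Expand the product and average over $y$. The term indexed by a subset $J$ has average zero unless $\sum_{j\in J}a_j\ell_j\in F$. The empty set contributes $1$, and the claim follows.

Applying the claim repeatedly, we find subspaces $0=F_0<\cdots<F_r=V^*$ and disjoint sets $J_1,\ldots,J_r$ such that
$$\ell_j\notin F_{s-1}\ \ (j\in J_s),\qquad F_s=F_{s-1}+\langle\ell_j\mid j\in J_s\rangle,\qquad\sum_{j\in J_s}a_j\ell_j\in F_{s-1}.$$
Put $h(j):=s$ for $j\in J_s$. Choose $B_s\subseteq J_s$ indexing a basis of $F_s/F_{s-1}$, and let $B:=\bigcup_sB_s$ and $E:=(\bigcup_sJ_s)\setminus B$. Write $\ell_j=\sum_{b\in B}\mu_{jb}\ell_b$. The coefficients $\mu_{jb}$ depend on $a$ only through $B$, and
\begin{equation}\label{eq:order}
h(j)\ge h(b)\qquad\text{whenever }j\in E\text{ and }\mu_{jb}\ne0.
\end{equation}
Let $\Gamma$ be the bipartite graph on $E\cup B$ whose edges are the pairs $(j,b)$ with $\mu_{jb}\ne0$ and $h(j)=h(b)$. Taking the coefficient of $\ell_b$ in $\sum_{j\in J_{h(b)}}a_j\ell_j$ gives
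\begin{equation}\label{eq:decode}
a_b=-\sum_{j\,:\,(j,b)\in\Gamma}\mu_{jb}a_j\qquad(b\in B).
\end{equation}
No vertex of $\Gamma$ is isolated: for $b\in B$ this follows from $a_b\ne0$, and for $j\in E$ from $\ell_j\notin F_{h(j)-1}$. In particular $E\neq\emptyset$, so $n\le k-1$. Choose a forest $\Theta$ consisting of a spanning tree of each component of $\Gamma$. Let $\delta_j$ be the degree of $j$ in $\Theta$, with $\delta_j:=0$ for $j\notin E\cup B$.

We show that $B$ and $\delta=(\delta_1,\ldots,\delta_k)$ determine $\Gamma$. Suppose that another vector $a'$ gives $h'$, $\Gamma'$ and $\Theta'$, with the same $B$ and $\delta$. The two graphs have the same vertex set, namely the support of $\delta$. Moreover,
$$\sum_{(j,b)\in\Theta'}(h(j)-h(b))=\sum_{j\in E}\delta_jh(j)-\sum_{b\in B}\delta_bh(b)=\sum_{(j,b)\in\Theta}(h(j)-h(b))=0.$$
By~\eqref{eq:order}, each term on the left is non-negative, and hence zero. So $h$ is constant on the components of $\Theta'$, which are those of $\Gamma'$. Thus $\Gamma'\subseteq\Gamma$, and equality holds by symmetry.

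By~\eqref{eq:decode}, the vector $a$ is now determined by $B$, $\delta$ and $(a_j)_{j\notin B}$. There are at most $2^k$ choices for $B$. The sums of $\delta$ over $B$ and over $[k]\setminus B$ are each at most $k-1$. So, given $B$, there are at most $\binom{k-1+n}{n}\binom{2k-1-n}{k-n}\le2^{3k-2}$ choices for $\delta$. Therefore $(p-1)^k\le2^{4k-2}(p-1)^{k-n}$, and
$$p^n\le2^n(p-1)^n\le2^{5k-3}\le2^{7(k-1)}.\qedhere$$
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{cosets}}

We begin with three lemmas used for both theorems. Let $\mathcal X$ be a subgroup-closed class of finite groups and let $c\ge1$. Denote by $P(r)$ the following statement: for each $s\le r$, every irredundant cover of a member of $\mathcal X$ by $s$ cosets has index at most $c^{s-1}$.

\begin{lemma}\label{contract}
Let $C_1,\ldots,C_k$ be cosets of $H_1,\ldots,H_k$ covering an arbitrary finite group $G$ irredundantly. Let $J\subsetneq[k]$ and let $K\le H_J$ with $K\in\mathcal X$. If $P(k-|J|)$ holds, then $|K:K\cap H_{[k]}|\le c^{k-|J|-1}$.
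\end{lemma}

\begin{proof}
We use induction on $k-|J|$. Let $x$ be a private point of some $C_j$ with $j\notin J$. Then $xK$ misses $C_i$ for every $i\in J$, so it has an irredundant subcover indexed by a non-empty set $J'$ disjoint from $J$. The sets $x^{-1}C_i\cap K$, for $i\in J'$, are cosets of the subgroups $H_i\cap K$ and cover $K$ irredundantly. Hence $|K:K\cap H_{J'}|\le c^{|J'|-1}$. If $J\cup J'=[k]$, we are done. Otherwise apply induction to $J\cup J'$ and $K\cap H_{J'}$, and multiply the two bounds.
\end{proof}

\begin{lemma}\label{reduce}
Suppose that, whenever $G\in\mathcal X$ is irredundantly covered by cosets of maximal subgroups $H_1,\ldots,H_k$, there is a non-empty $J\subseteq[k]$ with $|G:H_J|\le c^{|J|-1}$. Then $P(r)$ holds for every $r$.
\end{lemma}

\begin{proof}
Take a counterexample $G=\bigcup_{i=1}^kx_iH_i$ with $k$ minimal and, subject to this, with $\sum_i|G:H_i|$ minimal. Then $|G:H_{[k]}|>c^{k-1}$, so $k\ge2$ and each $H_i$ is proper. Lemma~\ref{contract}, applied with $K=H_J$, gives
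\begin{equation}\label{eq:slack}
|G:H_J|>c^{|J|}\qquad\text{for }\emptyset\ne J\subsetneq[k].
\end{equation}

Suppose $H_i<M<G$. Replace $x_iH_i$ by $x_iM$ and pass to an irredundant subcover, indexed by $J$ say. We have $i\in J$ because the original cover is irredundant, and $J\ne\{i\}$ because $M\neq G$. By minimality,
$$|G:H_{J\setminus\{i\}}|\le|G:M\cap H_{J\setminus\{i\}}|\le c^{|J|-1},$$
contrary to~\eqref{eq:slack}. So all the $H_i$ are maximal. The hypothesis now contradicts either~\eqref{eq:slack} or $|G:H_{[k]}|>c^{k-1}$.
\end{proof}

This argument follows the inductive proof of Hall's marriage theorem; for abelian groups, a reduction to maximal subgroups also appears in~\cite{NPT1}. By Lemmas~\ref{hyper} and~\ref{reduce}, \emph{every irredundant cover of an elementary abelian group by $k$ cosets has index at most $2^{7(k-1)}$.}

Next, let $C_1,\ldots,C_k$ be cosets of maximal subgroups $H_1,\ldots,H_k$ of $G$ which irredundantly cover a non-empty subset $X$. Suppose that $H_{[k]}$ is core-free. Then $G$ has trivial Frattini subgroup, and we may choose $R$, $W$, $L$, $N$ and $d$ as in Lemma~\ref{crown}.

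\begin{lemma}\label{step}
With this notation, suppose $XW=X$. Then there is $J\subseteq[k]$, with $|J|\ge2$ and $R\le H_J$, having the following properties.
\begin{enumerate}
\item If $N$ is non-abelian, there are positive integers $e$ and $s$, with $es\le4(|J|-1)$, such that
\begin{itemize}
\item $H_J$ contains a normal subgroup $Q$ of $G$ with $|G:Q|\le|L|^e$;
\item $G$ has a minimal normal subgroup $N_0\cong N$, with $G/C_G(N_0)\cong L$, and some coset of $N_0$ is covered by $s$ of the $C_j$, all with $N_0\nleq H_j$.
\end{itemize}
\item If $N$ is abelian, then $|G:WR|\le4^{|J|-1}$ and $|W:W\cap H_J|\le2^{7(|J|-1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Some $H_i$ does not contain $W$. Let $z$ be a private point of $C_i$. Then $zW\subseteq X$, and $zW$ misses every $C_j$ with $W\le H_j$. Let $J$ index an irredundant subcover of $zW$. No $H_j$ with $j\in J$ contains $W$. Hence $|J|\ge2$ and, by Lemma~\ref{crown}, $R\le H_J$.

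\smallskip
\noindent\textsc{Case 1:} $N$ is non-abelian.

Here $W=N_1\times\cdots\times N_d$, where each $N_a$ is minimal normal in $G$ and $G/C_G(N_a)\cong L$. A primitive group has at most two minimal normal subgroups, so each $H_j$ contains all but at most two of the $N_a$. Let $e\ge1$ be the number of $N_a$ not contained in $H_J$, and let $Q$ be the product of $R$ and the other $N_a$. Then $Q\le H_J$, and $G/Q\cong L_e$ has order at most $|L|^e$.

There are at most $2|J|$ pairs $(a,j)$ with $j\in J$ and $N_a\nleq H_j$. So one of these $e$ factors, say $N_0$, fails to lie in exactly $s$ of the $H_j$ with $j\in J$, where $1\le s\le2|J|/e$. Choose one such $j$, and a private point $z'$ of $C_j$ in the cover of $zW$. Then $z'N_0$ is covered by these $s$ cosets. Finally, $es\le2|J|\le4(|J|-1)$.

\smallskip
\noindent\textsc{Case 2:} $N$ is abelian.

For $j\in J$, the subgroup $H_j\cap W$ is a maximal $G$-submodule of $W\cong N^d$, so it has index $|N|$ in $W$. As $zW$ is covered, $|J|\ge|N|$. Since $L/N$ acts faithfully on $N$,
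$$|G:WR|=|L:N|\le|N|^{\log|N|}\le4^{|N|-1}\le4^{|J|-1}.$$
The second inequality in (2) holds because the cosets $z^{-1}C_j\cap W$, for $j\in J$, cover the elementary abelian group $W$ irredundantly.
\end{proof}

We prove Theorem~\ref{cosets} first, since its soluble case is needed for Theorem~\ref{main}.

\begin{proof}[Proof of Theorem~\ref{cosets}]
Let $\mathcal X$ be the class of groups in the statement and let $c:=2m^4\ge2^9$. We check the hypothesis of Lemma~\ref{reduce}. Since $\mathcal X$ is closed under quotients, we may assume that $H_{[k]}$ is core-free. Apply Lemma~\ref{step} with $X=G$.

If $N$ is non-abelian, Lemma~\ref{local}(1) gives either $|L|\le4^s$, or $|L|\le n!$ with $n\le\min(m,s)$. In both cases $|L|\le m^s$, and so
$$|G:H_J|\le|L|^e\le m^{es}\le c^{|J|-1}.$$
If $N$ is abelian, then $H_J$ contains $R(W\cap H_J)$, and so
$$|G:H_J|\le|G:WR|\,|W:W\cap H_J|\le2^{9(|J|-1)}\le c^{|J|-1}.\qedhere$$
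\end{proof}

The next lemma controls the non-abelian chief factors. To make the induction work, we consider covers of a coset by subgroups.

\begin{lemma}\label{nonab}
Let $Y\unlhd G$ and $G=\langle x\rangle Y$. Suppose that the subgroups $H_1,\ldots,H_k$ of $G$ cover $xY$ irredundantly. For $J\subseteq[k]$, put
$$\tau(J):=\sum_{T\in\mathcal T(G),\ T\nleq H_J}w(T).$$
Then $\tau([k])\le12(k-1)$.
\end{lemma}

\begin{proof}
Take a counterexample with $k$ minimal and, subject to this, with $\sum_i|G:H_i|$ minimal. As $xY$ generates $G$, we have $k\ge2$ and each $H_i$ is proper. Since $G/Y$ is cyclic, every member of $\mathcal T(G)$ lies in $Y$.

Let $\emptyset\ne J\subsetneq[k]$ and let $z\in xY$ be a private point of some $H_j$ with $j\notin J$. In the notation of Lemma~\ref{closure}, take $\mathcal S:=\{T\in\mathcal T(G)\mid T\le H_J\}$ and $Y_1:=Y(z)\le Y$. Suppose that $zy\in H_i$ for some $i\in J$ and $y\in Y_1$. Then $H_i$ contains $Y(zy)=Y_1$, and hence $z\in H_i$, a contradiction. Therefore $zY_1$ has an irredundant subcover indexed by a non-empty set $J'$ disjoint from $J$.

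Put $G_1:=\langle z\rangle Y_1$ and note that $\mathcal S\subseteq\mathcal T(G_1)$. By the minimality of $k$, the lemma holds for the cover of $zY_1$ by the subgroups $H_i\cap G_1$ with $i\in J'$. Thus
$$\tau(J\cup J')-\tau(J)=\sum_{T\in\mathcal S,\ T\nleq H_{J'}}w(T)\le12(|J'|-1).$$
Repeating this step until we reach $[k]$, we get $\tau([k])-\tau(J)\le12(k-|J|-1)$. Since $\tau([k])>12(k-1)$, it follows that
\begin{equation}\label{eq:slack2}
\tau(J)>12|J|\qquad\text{for }\emptyset\ne J\subsetneq[k].
\end{equation}

Suppose $H_i<M<G$. Replace $H_i$ by $M$ and take an irredundant subcover, indexed by $J$. As in Lemma~\ref{reduce}, we have $i\in J$ and $J\neq\{i\}$. Minimality gives $\tau(J\setminus\{i\})\le12(|J|-1)$, contrary to~\eqref{eq:slack2}. So every $H_i$ is maximal.

By Lemma~\ref{heads}, factoring out the core of $H_{[k]}$ does not change $\tau$. We may thus assume that $H_{[k]}$ is core-free, and choose $R$, $W$, $L$ and $N$ as in Lemma~\ref{crown}. Some $H_i$ does not contain $W$, and therefore contains $R$. By~\eqref{eq:slack2}, $\nu(G/R)\ge\tau(\{i\})>0$. So $L$ is non-abelian, and $[N,L]=N$. It follows that $W=[W,G]\le Y$, and Lemma~\ref{step} applies with $X=xY$. Let $J$ be the set it provides.

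If $N$ is non-abelian, then Lemmas~\ref{heads} and~\ref{local}(2) give
$$\tau(J)\le\nu(G/Q)\le e\log|L|\le3es\le12(|J|-1).$$
If $N$ is abelian, then
$$\tau(J)\le\nu(G/R)=\nu(G/WR)\le\log|G:WR|\le2(|J|-1).$$
In both cases we contradict~\eqref{eq:slack2} or, when $J=[k]$, the choice of the counterexample.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $D:=H_{[k]}$ and let $1=G_0<\cdots<G_t=G$ be a chief series. Then
$$|G:D|=\prod_{i=1}^tn_i,\qquad\text{where }n_i:=|G_i:(D\cap G_i)G_{i-1}|.$$
We bound the contributions of the non-abelian and the abelian chief factors separately.

Let $S$ be a simple direct factor of a non-abelian $G_i/G_{i-1}$. By Lemma~\ref{heads}, $S$ is the image of a unique $T_S\in\mathcal T(G)$, and $w(T_S)=\log|S|$. Different pairs $(i,S)$ give different subgroups $T_S$. If $T_S\le D$, then $S\le(D\cap G_i)G_{i-1}/G_{i-1}$. Hence Lemma~\ref{nonab}, with $Y=G$, yields
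\begin{equation}\label{eq:na}
\prod_{G_i/G_{i-1}\text{ non-abelian}}n_i\le\prod_{T_S\nleq D}|S|\le2^{12(k-1)}.
\end{equation}

Next, $G$ has a soluble subgroup $K$ such that $G_i\le KG_{i-1}$ whenever $G_i/G_{i-1}$ is abelian. To see this, use induction on $t$ and let $K_1/G_1$ be such a subgroup of $G/G_1$. If $G_1$ is abelian, take $K:=K_1$. Otherwise take $K$ minimal subject to $KG_1=K_1$. Then $K\cap G_1$ lies in the Frattini subgroup of $K$, so $K$ is soluble.

For an abelian factor we have $(K\cap G_i)G_{i-1}=G_i$. Therefore
\begin{equation}\label{eq:ab}
\prod_{G_i/G_{i-1}\text{ abelian}}n_i\le\prod_{i=1}^t|(K\cap G_i)G_{i-1}:(K\cap D\cap G_i)G_{i-1}|=|K:K\cap D|\le2^{9(k-1)}.
\end{equation}
The last inequality is Lemma~\ref{contract}, with $J=\emptyset$, $c=2^9$ and $\mathcal X$ the class of soluble groups; here $P(k)$ holds by Theorem~\ref{cosets}. Multiplying~\eqref{eq:na} and~\eqref{eq:ab}, we obtain $|G:D|\le2^{21(k-1)}$.
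\end{proof}

\end{document}
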